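\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jap}[1]{\langle #1\rangle}

\title[Arbitrary singular data and continuation beyond blowup]{Solutions with arbitrary singular data and continuation beyond blowup for a non-scaling invariant semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper deals with the equation
$$\partial_t u=\Delta u+|u|^{p-1}u\ln^\alpha(u^2+2),\qquad p>1,\quad \alpha\in\R.$$
When the space $L^q$ is supercritical, some nonnegative data in $L^q$ have no nonnegative solution, even for a short time. We show that this obstruction disappears if solutions may change sign. For Sobolev subcritical $p$, every datum in every supercritical space $L^q(\R^n)$ has a solution which is continuous in $L^q$ and classical for $t>0$, on any prescribed bounded time interval, and globally if $\alpha=0$. This is false for Sobolev supercritical powers. For $q=1$ no upper bound on $p$ is needed, bounded domains and the doubly critical case are included, and the solution can be made to follow any given trajectory. For $\alpha=0$ these results answer questions going back to Weissler and to Brezis and Cazenave. As a consequence, the stable blowup solution of Duong, Nguyen and Zaag can be continued beyond its blowup time, as a solution that is immediately classical again, if and only if its final profile is locally integrable.
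\end{abstract}

\maketitle

\section{Introduction.}

Let $p>1$ and $\alpha\in\R$. The subject of this paper is the problem
\begin{equation}\label{eq}
\partial_t u=\Delta u+F(u),\qquad u(0)=u_0,\qquad F(u)=|u|^{p-1}u\ln^\alpha(u^2+2),
\end{equation}
posed in $\R^n$ unless we say otherwise. It is scaling invariant only for $\alpha=0$. We write $p_F=1+2/n$ and $p_S=(n+2)/(n-2)$, with $p_S=\infty$ for $n\le2$.

Bounded data give a unique maximal solution, which may blow up in finite time. Following Bricmont and Kupiainen \cite{BK} and Merle and Zaag \cite{MZ}, who treated $\alpha=0$, Duong, Nguyen and Zaag \cite{DNZ} constructed for all $p$ and $\alpha$ a stable positive solution which blows up at a time $T$, at the origin only. If $\psi$ is the positive solution of $\psi'=F(\psi)$ that blows up at $T$, this solution satisfies
\begin{equation}\label{dnz1}
\sup_{x\in\R^n}\left|\frac{u(x,t)}{\psi(t)}-\Big(1+\frac{(p-1)|x|^2}{4p(T-t)|\ln(T-t)|}\Big)^{-\frac1{p-1}}\right|\to0\quad\text{as }t\to T,
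\end{equation}
and it converges in $\R^n\setminus\{0\}$ to a final profile $u^*$ with
\begin{equation}\label{dnz2}
u^*(x)\sim c_{p,\alpha}\,|x|^{-\frac2{p-1}}\,\big|\ln|x|\big|^{\frac{1-\alpha}{p-1}}\quad\text{as }x\to0,\qquad c_{p,\alpha}>0.
\end{equation}
Rates and profiles have since been obtained for large classes of solutions and of non-scaling invariant nonlinearities, see Hamza and Zaag \cite{HZ}, Chabi and Souplet \cite{CS}, and Fujishima, Ichiya and Ioku \cite{FII}. These descriptions stop at time $T$. To go further one has to solve \eqref{eq} with the singular datum $u^*$. This leads to an older question: which unbounded data have a solution?

We call $u$ a \emph{classical $L^q$ solution} on $[0,T]$ if $u\in C([0,T];L^q)$, $u(0)=u_0$, and $u$ is a bounded classical solution on $[\tau,T]$ for every $\tau>0$. For $\alpha=0$, Weissler \cite{W} and Brezis and Cazenave \cite{BrC} proved local existence and uniqueness of such solutions when $p<1+2q/n$, and when $p=1+2q/n$ with $q>1$. In all other cases there are nonnegative data in $L^q$ without any nonnegative local solution \cite{W,BP,CZ}. Laister, Robinson, Sier\.z\c{e}ga and Vidal-L\'opez \cite{LRSV} found the corresponding criterion for general nondecreasing nonlinearities. For our $F$, their supercritical range reads
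\begin{align}
q>1:&\qquad p>1+2q/n,\quad\text{or}\quad p=1+2q/n\ \text{ and }\ \alpha>0,\label{Sq}\\
q=1:&\qquad p>p_F,\quad\text{or}\quad p=p_F\ \text{ and }\ \alpha\ge-1.\label{S1}
\end{align}
In the same spirit, blowup of positive solutions is complete for subcritical powers (Baras and Cohen \cite{BaC}). The known solutions which blow up and then become regular again require $p>p_S$ \cite{GV,FMP}.

All these nonexistence results use the sign of the solution. Brezis and Cazenave \cite[Section 7]{BrC} asked whether there are data with no solution at all, and singled out the doubly critical case $q=1$, $p=p_F$. The closest work we know is that of Cazenave, Dickstein, Naumkin and Weissler \cite{CDNW1,CDNW2}. For $\alpha=0$ and $p<p_S$ they found sign-changing self-similar solutions with the data $\mu|x|^{-2/(p-1)}$, for every $\mu$, and they treated perturbations of these data away from the origin. Their method does not reach general data, nor the profile \eqref{dnz2}.

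Our main result is that in the Sobolev subcritical range every datum has a solution, and that its lifespan does not depend on the datum.

\begin{theorem}[Existence for all data in a supercritical space]\label{thq}
Let $p<p_S$, let $q>1$ satisfy \eqref{Sq}, and let $0<T<\infty$. For every $u_0\in L^q(\R^n)$, problem \eqref{eq} has a classical $L^q$ solution $u$ on $[0,T]$. It satisfies $F(u)\in L^1_{loc}(\R^n\times[0,T])$ and
$$\|u(t)\|_{L^q}\le C\|u_0\|_{L^q},\qquad \|u(t)\|_{L^\infty}\le C\big(t\ln^\alpha(2+1/t)\big)^{-\frac1{p-1}},$$
where $C$ depends only on $n,p,\alpha,q,T$. If $\alpha=0$, one can take the time interval $[0,\infty)$.
\end{theorem}

In $L^1$ we need no upper bound on $p$, and we can prescribe the later behavior of the solution.

\begin{theorem}[Solutions with prescribed datum and prescribed behavior]\label{th1}
Assume \eqref{S1}. Let $\Omega$ be $\R^n$, or a smooth bounded domain with the homogeneous Dirichlet condition. Let $\bar u$ be any bounded solution of the equation on $\Omega\times[0,T]$, let $u_0-\bar u(0)\in L^1(\Omega)$, and let $0<\delta<T$. Then there is a solution $u$, bounded and classical on $[\tau,T]$ for every $\tau>0$, such that
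\begin{itemize}
\item[$(i)$] $u-\bar u\in C([0,T];L^1(\Omega))$, $u(0)=u_0$, and $F(u)-F(\bar u)\in L^1(\Omega\times(0,T))$;
\item[$(ii)$] $\|u(t)-\bar u(t)\|_{L^1\cap L^\infty}\le\delta$ for $\delta\le t\le T$.
\end{itemize}
If $u_0=0$ and $0\le\bar u(0)\in C_c(\Omega)$, one can take $u\ge0$.
\end{theorem}

\begin{remark}
The choice $\bar u=0$ gives a classical $L^1$ solution for every $u_0\in L^1(\Omega)$. For small $\delta$ it is global if $p>p_F$ or if $\Omega$ is bounded, by the small data theory. In particular, in a bounded domain no datum in any $L^q$ is without a solution. Together with \cite{W}, the two theorems also show that for $\alpha=0$, $1<p<p_S$ and \emph{all} $q\in[1,\infty)$, every $u_0\in L^q(\R^n)$ has a local classical $L^q$ solution. For $\alpha=0$ the conditions \eqref{Sq} and \eqref{S1} are optimal: when they fail, solutions are unique, so data that blow up have no solution on long intervals.
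\end{remark}

\begin{remark}
Varying $\bar u$, we see that under \eqref{S1} uniqueness of classical $L^1$ solutions fails for every datum, and that it fails among nonnegative solutions for $u_0=0$. For $\alpha=0$, examples of nonuniqueness were known for $p_F<p<p_S$ \cite{HW,Ba}, and more recently for $p$ between $p_F$ and the Joseph--Lundgren exponent \cite{GHLL}.
\end{remark}

We can now return to the blowup solution of \cite{DNZ}.

\begin{corollary}[Continuation of the stable blowup solution]\label{cor}
Let $u\ge0$ be a solution of \eqref{eq} on $[0,T)$ satisfying \eqref{dnz1} and \eqref{dnz2}.
\begin{itemize}
\item[$(i)$] It extends to some interval $[0,T']$, $T'>T$, as a distributional solution which is classical for $t\ne T$, if and only if $p>p_F$, or $p=p_F$ and $\alpha>p_F$.
\item[$(ii)$] Let $p_F<p<p_S$ and $1<q<n(p-1)/2$. Then $T'$ is arbitrary. The extension can be chosen continuous in time with values in $L^q_{loc}$, and classical outside $S\times\{T\}$, where $S$ is a closed countable set with no accumulation point other than the origin.
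\end{itemize}
\end{corollary}

Our last result shows that an upper bound on $p$ is necessary in Theorem \ref{thq}.

\begin{theorem}[Nonexistence without a sign condition]\label{thno}
Let $\alpha=0$, $p>p_S$ and $p+1\le q<n(p-1)/2$. There is $u_0\in L^q(\R^n)$ for which \eqref{eq} has no classical $L^q$ solution on any interval $[0,T]$.
\end{theorem}

\begin{remark}
For $p\ge p_S$ and $1<q<p+1$, we do not know whether continuity in $L^q$ can always be achieved. Nor do we know whether $S=\{0\}$ is possible in Corollary \ref{cor}.
\end{remark}

\section{Formulation of the problem.}

We first explain the mechanism and then introduce the objects used in the proof of Theorem \ref{thq}. Throughout the paper, $G_t$ is the heat kernel, and
$$m=\frac2{p-1},\qquad g(s)=\frac{F(s)}s,\qquad \jap y=\sqrt{1+|y|^2},\qquad \zeta(x,t)=e^{-\jap{x/\sqrt t}}.$$

\subsection{A formal approach.}
Take $\alpha=0$ and $p>p_F$. A bump of width $\lambda$ and height of order $\lambda^{-m}$ feels the nonlinearity for a time of order $\lambda^2$. If it does not blow up, its mass is multiplied by a fixed factor, and afterwards it just diffuses. This mass, of order $\lambda^{n-m}$, is small. A sparse cloud of such bumps therefore soon looks like a smooth function whose mass is larger than that of the cloud. If each bump is in turn replaced by a cloud, and so on, mass is created from nothing. Since $F$ is odd, it can have either sign. We use it to erase the datum before the datum can cause blowup. This is the proof of Theorem \ref{th1}.

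For $q>1$ the scales cannot be chosen freely. Erasing a function of height $M$ on a set $E$ with bumps of height $H$ contributes $MH^{q-1}|E|$ to $\|u\|_{L^q}^q$, so $H/M$ has to stay bounded. Hence the part of the datum with height about $M$ must be erased at a time comparable to $M^{1-p}$, with estimates uniform in $M$. Until then, each bump must grow from nothing. The model is the solution $t^{-m/2}W(x/\sqrt t)$ of Haraux and Weissler \cite{HW}, which exists for $p_F<p<p_S$ and tends to $0$ in $L^q$ as $t\to0$ when $mq<n$. We call such bumps \emph{seeds}. All seeds are present from the start, they interact, and each is unstable. They will be tuned simultaneously by a fixed point argument.

Cascades coming from arbitrarily small scales are familiar in fluid mechanics, see Shnirelman \cite{Sh} and, for solutions that are smooth at positive times, Coiculescu and Palasek \cite{CP}. Our seeds are found by a threshold argument in the spirit of \cite{NST}, and they are bounded by means of the Liouville theorem of Quittner \cite{Q}. The splitting of the datum is of Calder\'on--Zygmund type.

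\subsection{Scales, weights and nodes.}
Fix $p,\alpha,q,T$ as in Theorem \ref{thq}. Since $mq\le n$, we can fix $\kappa,r,m'$ with
$$0<\kappa\le\frac{p-1}2,\qquad 1+\kappa<r<q,\qquad m<m'<\frac n{1+\kappa}.$$
The natural amplitude at time $t\in(0,2T]$ is
$$A(t)=\big(t\ln^\alpha(K/t)\big)^{-\frac1{p-1}},$$
where $K$ is the large constant of Lemma \ref{lemA}. We use three parameters, chosen in this order: a large number $D$, a large even integer $\Lambda\ge3D$, and a small $\varepsilon>0$. For $j\ge0$ set
$$t_j=T\Lambda^{-2j},\qquad \ell_j=D\sqrt{t_j},\qquad M_j=\varepsilon A(t_j).$$
By Lemma \ref{lemA}, $\Lambda^{m/2}\le M_j/M_{j-1}\le\Lambda^{m'}$.

Let $u_0\in L^q+L^\infty$, and let $u_0^j=\max(-M_j,\min(u_0,M_j))$. With $\mathcal M$ the maximal operator over cubes, define
$$h=\big(\mathcal M|u_0|^r\big)^{1/r},\qquad h_j=\min(h,M_j),\qquad \omega_j=M_j^{-\kappa}h_j^{1+\kappa},\qquad \tilde\omega_j=M_{j-1}^{-\kappa}h_j^{1+\kappa}.$$
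Inequalities involving these functions hold almost everywhere. We have $|u_0|\le h$ and $\|h\|_{L^q}\le C\|u_0\|_{L^q}$. The definitions give
\begin{equation}\label{weights}
\begin{gathered}
\Lambda^{m\kappa/2}\omega_j\le\tilde\omega_j\le\Lambda^{m'(1+\kappa)}\omega_{j-1},\qquad |u_0^j-u_0^{j-1}|\le\tilde\omega_j,\\
\min(\tilde\omega_j,M_{j-1})=\omega_{j-1}\le h_{j-1}.
\end{gathered}
\end{equation}
Coifman and Rochberg \cite{CR} proved that $\mathcal M((\mathcal Mf)^\gamma)\le C_{n,\gamma}(\mathcal Mf)^\gamma$ if $0<\gamma<1$ and $\mathcal Mf$ is finite almost everywhere. This inequality is preserved when one takes the minimum with a constant. Hence, with $E_s(x)=s^{-n/2}e^{-|x|/\sqrt s}$,
\begin{equation}\label{A1}
\mathcal M\phi+G_s*\phi+E_s*\phi\le C\phi\qquad\text{for all }s>0\text{ and }\phi\in\{h_j,\omega_j,\tilde\omega_j\}.
\end{equation}

For $j\ge1$, the \emph{cubes of level $j$} are the sets $\ell_j(k+[0,1)^n)$, $k\in\mathbb Z^n$. Such a cube $Q$ is \emph{heavy} if $h>M_{j-1}$ almost everywhere in $Q$, and \emph{light} otherwise. Put $B_Q=\int_Q\tilde\omega_j$. By \eqref{A1},
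\begin{equation}\label{light}
B_Q\le CM_{j-1}|Q|\qquad\text{if $Q$ is light}.
\end{equation}
The \emph{nodes} of a heavy cube of level $j$ are its $n^n$ points whose coordinates are odd multiples of $\ell_j/2n$. Let $\mathcal N_j$ be the set of nodes of levels $1,\dots,j$, with $\mathcal N_0=\emptyset$. Since $\Lambda$ is even, nodes of different levels are distinct, and
\begin{equation}\label{sep}
\mathcal N_j\subset(\ell_j/2n)\,\mathbb Z^n.
\end{equation}
For the nodes $a$ of a heavy cube $Q$, let $P_a$ be the Lagrange polynomials, of degree at most $n-1$ in each variable, such that $P_a(b)=\delta_{ab}$ for all nodes $b$ of $Q$. By scaling from the unit cube, fix $\chi_a\in C_c^\infty(Q)$ with $\int\chi_aP_b=\delta_{ab}$ and $|\chi_a|\le C\ell_j^{-n}$.

\section{Proof of the existence results assuming two technical propositions.}

\subsection{The case $q>1$.}
The seeds are provided by the following statement, proved in Section \ref{secseed}.

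\begin{proposition}[A seed with prescribed final mass]\label{seed}
There are $\eta>0$ and $C_1$ with the following property. Let $0<t_*\le\tau\le T$, and let $\mu\in\R$ and $V\in L^\infty(\R^n\times(t_*,\tau))$ satisfy
$$|\mu|\le\eta\,\tau^{n/2}A(\tau),\qquad t|V(x,t)|\le\eta\jap{x/\sqrt t}.$$
Then there is exactly one $\beta\in\R$ such that the bounded solution of
\begin{equation}\label{seedeq}
\partial_t\sigma=\Delta\sigma+F(\sigma)+V\sigma,\qquad\sigma(t_*)=\beta G_{t_*}
\end{equation}
exists on $[t_*,\tau]$ and has $\int\sigma(\tau)=\mu$. This solution satisfies
\begin{equation}\label{seedest}
|\sigma(x,t)|\le C_1A(t)\zeta(x,t),\qquad|\sigma(x,\tau)|\le C_1|\mu|\tau^{-n/2}\zeta(x,\tau).
\end{equation}
The map $(\mu,V)\mapsto\sigma$ is continuous from $\R\times L^\infty$ to $C([t_*,\tau];C_0(\R^n))$ and has relatively compact range.
\end{proposition}

Theorem \ref{thq} will follow from a pointwise estimate.

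\begin{proposition}[A solution that follows the truncated datum]\label{main}
There are $D,\Lambda,\varepsilon,C$, independent of $u_0\in L^q+L^\infty$, and a classical solution $u$ of $\partial_tu=\Delta u+F(u)$ on $\R^n\times(0,T]$, such that for $j\ge0$ and $t_{j+1}\le t\le t_j$,
\begin{equation}\label{point}
\big|u(x,t)-e^{t\Delta}u_0^j(x)\big|\le C\omega_j(x)+CA(t)\sum_{a\in\mathcal N_j}\zeta(x-a,t).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{sep} the sum in \eqref{point} is bounded, so \eqref{point} implies $|u|\le CA(t)$. By parabolic compactness it is thus enough to construct, for every $J\ge1$, a solution on $[t_J,T]$ which satisfies \eqref{point} for $j<J$, with constants independent of $J$. For the same reason we may assume $u_0\in L^q$. Indeed, replacing $u_0$ by $u_0\mathbf 1_{\{|x|<R\}}$ decreases $\omega_j$ and $\mathcal N_j$, and we can then let $R\to\infty$. Now $h\in L^q$, so $\mathcal N_J$ is finite.

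In Steps 1--3, constants $C$ are independent of $D,\Lambda,\varepsilon$, while constants $C_\Lambda$ may depend on $D$ and $\Lambda$. None depends on $j$, $J$ or $u_0$.

\medskip
\noindent\emph{Step 1: The unknowns.} To each node $a$ of a heavy cube $Q$ of level $j\le J$ we attach a number $\mu_a$ and a potential $V_a\in L^\infty(\R^n\times(t_J,t_j))$ with
\begin{equation}\label{X}
|\mu_a|\le K_0B_Q,\qquad t|V_a|\le\eta\jap{(x-a)/\sqrt t}.
\end{equation}
The constant $K_0$ is fixed in Step 2. These families form a closed convex subset $\mathcal X$ of a Banach space. Since $B_Q\le C_\Lambda\varepsilon\, t_j^{n/2}A(t_j)$, Proposition \ref{seed} applies for small $\varepsilon$, after a translation by $a$, with $t_*=t_J$ and $\tau=t_j$. It gives a seed $\sigma_a$ on $[t_J,t_j]$ with potential $V_a$ and final mass $\mu_a$. We set
$$\Sigma(t)=\sum_{a\in\mathcal N_j}\sigma_a(t)\qquad\text{for }t_{j+1}<t<t_j.$$

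\medskip
\noindent\emph{Step 2: The background.} We define a function $w$ which solves $\partial_tw=\Delta w+F(w)$ between the times $t_j$ and jumps at these times. We start from $w(t_J^-)=e^{t_J\Delta}u_0^J$, and we prove by downward induction that
\begin{equation}\label{ind}
|w(t_j^-)-e^{t_j\Delta}u_0^j|\le K_1\omega_j,
\end{equation}
with $K_1$ independent of $D,\Lambda,\varepsilon$.

Assume \eqref{ind} for some $j\ge1$, and let $f=w(t_j^-)-e^{t_j\Delta}u_0^{j-1}$. If $\Lambda^{m\kappa/2}\ge K_1$, then \eqref{weights} and \eqref{A1} give $|f|\le C\tilde\omega_j$ with $C$ independent of $K_1$. For a light cube $Q$ of level $j$ set $f_Q=f\mathbf 1_Q$. For a heavy one set
$$\nu_a=\int\Big(f\mathbf 1_Q+\sum_b\sigma_b(t_j)\Big)P_a,\qquad f_Q=f\mathbf 1_Q+\sum_b\big(\sigma_b(t_j)-\nu_b\chi_b\big),$$
where $a$ and $b$ range over the nodes of $Q$. Then $f_Q$ is orthogonal to all polynomials of degree at most $n-1$. The terms $\nu_b\chi_b$ are artificial and will vanish at the fixed point. By \eqref{seedest},
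$$\Big|\int\sigma_b(t_j)P_a-\mu_b\delta_{ab}\Big|=\Big|\int\sigma_b(t_j)\big(P_a-P_a(b)\big)\Big|\le\frac CD|\mu_b|.$$
Hence $\mu_a':=\mu_a-\nu_a$ satisfies $|\mu'_a|\le C(1+K_0/D)B_Q$. Choosing $K_0=2C$ and $D\ge K_0$, we get
\begin{equation}\label{newmu}
|\mu'_a|\le K_0B_Q,\qquad|\nu_a|\le2K_0B_Q.
\end{equation}
We restart $w$ from
\begin{equation}\label{jump}
w(t_j^+)=e^{t_j\Delta}u_0^{j-1}+\sum_Qf_Q=w(t_j^-)+\sum_{a\in\mathcal N_j\setminus\mathcal N_{j-1}}\big(\sigma_a(t_j)-\nu_a\chi_a\big).
\end{equation}

\emph{The linear evolution.} Let $s=t_{j-1}-t_j$. Then $\sqrt s\ge2\ell_j$, so the values of $E_s(x-\cdot)$ on a cube of level $j$ are comparable to each other. For a light cube we get $|e^{s\Delta}f_Q|\le CE_s*(\tilde\omega_j\mathbf 1_Q)$ and, by \eqref{light}, also $|e^{s\Delta}f_Q|\le CM_{j-1}E_s*\mathbf 1_Q$. Therefore
\begin{equation}\label{sumlight}
\sum_{Q\text{ light}}|e^{s\Delta}f_Q|\le C_2\min(\tilde\omega_j,M_{j-1})=C_2\,\omega_{j-1}.
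\end{equation}
For a heavy cube with center $x_Q$, \eqref{seedest} and \eqref{newmu} give
$$\int|f_Q(z)|\,|z-x_Q|^ne^{|z-x_Q|/\sqrt s}\,dz\le C\ell_j^nB_Q.$$
We subtract from $G_s(x-\cdot)$ its Taylor polynomial of degree $n-1$ at $x_Q$, and use $|\nabla^nG_s|\le Cs^{-n/2}E_s$. This yields $|e^{s\Delta}f_Q|\le C(D/\Lambda)^nE_s*(\tilde\omega_j\mathbf 1_Q)$. Since $m'(1+\kappa)<n$, for large $\Lambda$ we obtain
\begin{equation}\label{sumheavy}
\sum_{Q\text{ heavy}}|e^{s\Delta}f_Q|\le C(D/\Lambda)^n\Lambda^{m'(1+\kappa)}\omega_{j-1}\le\omega_{j-1}.
\end{equation}

\emph{The nonlinear term.} For a node $a$ of $Q$ we have $|\sigma_a(t_j)|+|\nu_a\chi_a|\le CD^nE_{\ell_j^2}*(\tilde\omega_j\mathbf 1_Q)$. Thus
\begin{equation}\label{crude}
\sum_Q|f_Q|\le C_\Lambda\omega_{j-1},\qquad|w(t_j^+)|\le C_\Lambda h_{j-1}\le C_\Lambda\varepsilon A(t_{j-1}).
\end{equation}
As long as $t\le t_{j-1}$ and $\|w\|_{L^\infty}\le3\|w(t_j^+)\|_{L^\infty}$, Lemma \ref{lemA} gives $\int_{t_j}^t\|g(w)\|_{L^\infty}\le C_\Lambda\varepsilon^\kappa\le\ln2$. So $w$ exists on $[t_j,t_{j-1}]$, and on this interval
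$$|w(t)|\le2e^{(t-t_j)\Delta}|w(t_j^+)|\le C_\Lambda h_{j-1},\qquad t|F(w)|\le C_\Lambda\varepsilon^\kappa\omega_{j-1}.$$
By \eqref{A1}, the Duhamel integral of $F(w)$ is at most $\omega_{j-1}$ for small $\varepsilon$. With \eqref{sumlight} and \eqref{sumheavy}, this proves \eqref{ind} at level $j-1$ for $K_1=C_2+2$. Using \eqref{crude} instead, we also get
\begin{equation}\label{west}
|w(t)-e^{t\Delta}u_0^{j-1}|\le C_\Lambda\omega_{j-1},\qquad|w(t)|\le C_\Lambda\varepsilon A(t)\qquad\text{for }t_j<t<t_{j-1}.
\end{equation}

\medskip
\noindent\emph{Step 3: The interaction.} On the time interval of $\sigma_a$, define
$$V_a'=\int_0^1\big[F'(w+\lambda\Sigma)-F'(\lambda\sigma_a)\big]\,d\lambda.$$
By \eqref{sep} and \eqref{seedest}, $|\Sigma|\le CA(t)$. Also $|w|\le A(t)$ for small $\varepsilon$. Hence Lemma \ref{lemA} gives $t|V_a'|\le C_3$, with $C_3$ independent of $D,\Lambda,\varepsilon$. So $V_a'$ satisfies \eqref{X} wherever $\jap{(x-a)/\sqrt t}\ge C_3/\eta$.

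In the remaining region we use that the nodes contributing to $\Sigma(t)$ lie on a lattice of mesh at least $D\sqrt t/2n$. For large $D$ this gives there
$$|w|+|\Sigma-\sigma_a|\le\big(C_\Lambda\varepsilon+Ce^{-D/4n}\big)A(t).$$
By the equicontinuity in Lemma \ref{lemA}, $t|V_a'|\le\eta$ in this region if $D$ is large and $\varepsilon$ is small. The conditions on $D$ do not involve $\Lambda$ or $\varepsilon$, and those on $\Lambda$ do not involve $\varepsilon$, so they can all be met.

\medskip
\noindent\emph{Step 4: The fixed point.} By \eqref{newmu} and Step 3, the map $(\mu_a,V_a)\mapsto(\mu_a',V_a')$ sends $\mathcal X$ into itself. The seeds depend continuously on the unknowns and stay in compact sets. By \eqref{jump} and induction, the same holds for $w$ in each space $C([t_j,t_{j-1}];C_0(\R^n))$. So the map is continuous with relatively compact range, and Schauder's theorem gives a fixed point.

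At this point all $\nu_a$ vanish, so $u=w+\Sigma$ has no jumps by \eqref{jump}. Moreover $V_a=V'_a$ means that
$$\partial_t\sigma_a-\Delta\sigma_a=\sigma_a\int_0^1F'(w+\lambda\Sigma)\,d\lambda.$$
Summing over $a$ gives $\partial_t\Sigma-\Delta\Sigma=F(w+\Sigma)-F(w)$. Hence $u$ solves the equation on $[t_J,T]$, and \eqref{point} follows from \eqref{west} and \eqref{seedest}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thq}]
Let $u_0\in L^q$ and let $u$ be given by Proposition \ref{main}. We already know that $|u|\le CA(t)$, which is the $L^\infty$ bound. As $t\to0$ we have $e^{t\Delta}u_0^j\to u_0$ in $L^q$. Also $\omega_j\le h$, and $\omega_j\to0$ in $L^q$ by dominated convergence.

Let $Z(t)$ be the last term of \eqref{point}, and put $e_i=M_{i-1}^q|\{h>M_{i-1}\}|$. Since the $M_i$ grow geometrically, $\sum_ie_i\le C\|h\|_{L^q}^q$. The number of nodes of level $i$ is at most $n^n\ell_i^{-n}|\{h>M_{i-1}\}|\le Ce_i/\Theta(t_i)$, where $\Theta(t)=t^{n/2}A(t)^q$. As the sum in \eqref{point} is bounded,
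$$\|Z(t)\|_{L^q}^q\le CA(t)^qt^{n/2}\,\#\mathcal N_j\le C\sum_{i\le j}\frac{\Theta(t_j)}{\Theta(t_i)}\,e_i.$$
By Lemma \ref{lemA}, $\Theta$ is nondecreasing and $\Theta(0^+)=0$. So the right-hand side is at most $C\|u_0\|_{L^q}^q$ and tends to $0$ as $j\to\infty$. This gives the $L^q$ bound and the continuity at $t=0$. Continuity for $t>0$ follows from Duhamel's formula. Next, $|F(u)|\le Ct^{-1}A(t)^{-\kappa}|u|^{1+\kappa}$, which is locally integrable up to $t=0$ because $1+\kappa<q$.

If $\alpha=0$, scaling shows that the constants found for $T=1$ work for every $T$. Take $T=\Lambda^{2k}$ and renumber the levels so that $t_j=\Lambda^{-2j}$. Letting $k\to\infty$, we obtain a global solution satisfying \eqref{point} with levels indexed by $\mathbb Z$. The estimates above are unchanged.
\end{proof}

\begin{remark}\label{local}
If only $u_0\in L^q+L^\infty$, then $h\le h'+C$ with $h'\in L^q$. The nodes of all but finitely many levels are then counted as above. The others lie on a fixed lattice, and their contribution to $Z(t)$ tends to $0$ in $L^q_{loc}$. Hence $u(t)\to u_0$ in $L^q_{loc}$, and $F(u)\in L^1_{loc}(\R^n\times[0,T])$.

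Suppose in addition that $u_0$ is bounded near a point $x_0$. Then so is $h$, and a neighborhood of $x_0$ contains only finitely many nodes. If $x_0$ is not a node, \eqref{point} shows that $u$ is bounded near $(x_0,0)$.
\end{remark}

\subsection{The case $q=1$.}
The key statement, proved in Section \ref{secamp}, is that a part of the datum can be traded for a part with smaller mass.

\begin{proposition}[Amplification of mass]\label{amp}
Assume \eqref{S1} and let $\Omega$ be as in Theorem \ref{th1}. There are $\theta<1$ and $C$, depending only on $n,p,\alpha$, with the following property. Let $v_0\in L^\infty(\Omega)$, $b\in C_c(\Omega)$ and $0<\delta<T$. Suppose that the solution $u$ with datum $v_0+b$ is bounded on $[0,T]$. Then there is $b'\in C_c(\Omega)$, nonnegative if $b$ is, such that the solution $u'$ with datum $v_0+b'$ is bounded on $[0,T]$ and
\begin{gather*}
\|b'\|_{L^1}\le\theta\|b\|_{L^1},\qquad\sup_{[\delta,T]}\|u'-u\|_{L^1\cap L^\infty}\le\delta,\\
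\sup_{[0,T]}\|u'-u\|_{L^1}+\|F(u')-F(u)\|_{L^1(\Omega\times(0,T))}\le C\|b\|_{L^1}.
\end{gather*}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th1}]
Choose $d_k\in C_c(\Omega)$ with $d_0=0$, $d_k\to u_0-\bar u(0)$ in $L^1$ and $\sum\|d_{k+1}-d_k\|_{L^1}<\infty$. We construct bounded solutions $u^{(k)}$ on $[0,T]$ with data $\bar u(0)+d_k+b_k$, where $b_k\in C_c(\Omega)$. We start with $u^{(0)}=\bar u$ and $b_0=0$. Given $u^{(k)}$, we apply Proposition \ref{amp} with
$$v_0=\bar u(0)+d_{k+1},\qquad b=b_k+d_k-d_{k+1},$$
and with $2^{-k-1}\delta$ in place of $\delta$. We set $b_{k+1}=b'$ and $u^{(k+1)}=u'$. Then
$$\|b_{k+1}\|_{L^1}\le\theta\big(\|b_k\|_{L^1}+\|d_{k+1}-d_k\|_{L^1}\big),$$
so $\sum\|b_k\|_{L^1}<\infty$. Consequently $u^{(k)}-\bar u$ converges in $C([0,T];L^1)$, $F(u^{(k)})-F(\bar u)$ converges in $L^1(\Omega\times(0,T))$, and $u^{(k)}$ converges uniformly on $\Omega\times[\tau,T]$ for every $\tau>0$. The limit satisfies $(i)$ and $(ii)$.

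For the last assertion take $d_k=-\bar u(0)$ for $k\ge1$. Then $u^{(k)}(0)=b_k\ge0$ for all $k\ge1$.
\end{proof}

\subsection{Continuation beyond blowup.}
\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{dnz2} and Lemma \ref{lemdom}, the condition in $(i)$ says exactly that $u^*\in L^1_{loc}$. If a distributional extension exists, then $\int u(t)\phi$ stays bounded as $t\uparrow T$ for each $\phi\in C_c^\infty$. Since $u\ge0$, Fatou's lemma gives $u^*\in L^1_{loc}$.

Conversely, let $u^*\in L^q_{loc}$ for some $q\ge1$. By Lemma \ref{lemdom}, $u^*\in L^q+L^\infty$ and $u(t)\to u^*$ in $L^q_{loc}$. Testing the equation and using $F(u)\ge0$, we get $F(u)\in L^1_{loc}(\R^n\times[0,T])$. For $(i)$ we restart from $u^*$ by Theorem \ref{th1}, where $\bar u$ is the local solution with datum $u^*\mathbf 1_{\{|x|>1\}}$. For $(ii)$ we restart by Proposition \ref{main} and Remark \ref{local}. In both cases the resulting function is continuous in $L^q_{loc}$, is classical for $t\ne T$, and has $F(u)\in L^1_{loc}$. So it solves the equation in the sense of distributions across $t=T$.

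In case $(ii)$, let $S$ consist of the origin and the nodes. By Remark \ref{local}, $S$ accumulates only at the origin, and the extension is locally bounded, hence classical, outside $S\times\{T\}$.
\end{proof}

\section{Proof of Proposition \ref{seed}.}\label{secseed}

Since $F$ is odd, we may assume $\mu\ge0$ and $\beta\ge0$. Extend $V$ by $0$ to $(\tau,2\tau)$, and let $I$ be the set of $\beta\ge0$ for which the solution of \eqref{seedeq} is bounded on $[t_*,2\tau]$. By comparison and continuous dependence, $I=[0,\beta^*)$ for some $\beta^*\in(0,\infty]$. We write $y=x/\sqrt t$ and assume $\eta\le1/4$. The constants below do not depend on $t_*,\tau,V,\beta$ or $\eta$. A direct computation gives
\begin{equation}\label{zeta}
t(\partial_t\pm\Delta)\zeta\ge\big(\tfrac12\jap y-n-1\big)\zeta.
\end{equation}

\medskip
\noindent\emph{Step 1: A bound for the potential.} Let $\beta\in I$. By Lemma \ref{lemA}, the function $v(y,s)=\sigma(\sqrt{t_*}\,y,t_*s)/A(t_*)$ satisfies
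$$\partial_sv\ge\Delta v+cv^{1+\kappa}-Cv\qquad\text{for }|y|<1,\ 1<s<2.$$
We test with the first Dirichlet eigenfunction $\phi_1$ of the unit ball and use Jensen's inequality. Since $v$ does not blow up, $\int v(1)\phi_1\le C$. Hence $\beta\le Ct_*^{n/2}A(t_*)$. In particular $\beta^*<\infty$ and $\sigma(t_*)\le C_4A(t_*)\zeta(t_*)$.

By \eqref{zeta} and Lemma \ref{lemA}, for a large constant $k$ the function $C_4(t/t_*)^kA(t)\zeta$ is a supersolution of \eqref{seedeq} on $[t_*,2^{1/k}t_*]$. So $tg(\sigma)\le C$ on this interval. For $2^{1/k}t_*\le t\le\tau$, we apply Lemma \ref{univ} at $(x,t)$ with $\rho=c\sqrt t$, and obtain $tg(\sigma)\le C(1+\eta\jap y)$. Therefore, for small $\eta$, $\sigma$ solves on $[t_*,\tau]$ the linear equation
\begin{equation}\label{lin}
\partial_t\sigma=\Delta\sigma+P\sigma,\qquad-\tfrac14\jap y\le tP\le C+\tfrac14\jap y,
\end{equation}
where $P=g(\sigma)+V$ is a bounded function.

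\medskip
\noindent\emph{Step 2: Localization.} By \eqref{zeta} there is a constant $L$ such that $\lambda(t)\zeta$ is a supersolution of \eqref{lin} in $\{|y|\ge L\}$ whenever $\lambda>0$ and $t\lambda'\ge-(2n+1)\lambda$. For such $\lambda$ the maximum principle shows that
\begin{equation}\label{ext}
\sigma\le\lambda\zeta\ \text{ on }\{t=t_*\}\cup\{|y|\le L\}\quad\Longrightarrow\quad\sigma\le\lambda\zeta\ \text{ on }\R^n\times[t_*,\tau].
\end{equation}
For $|y|\le L$ we have $tg(\sigma)\le C$, hence $\sigma\le CA(t)$ by Lemma \ref{lemA}. Taking $\lambda=C_1A$ in \eqref{ext} proves the first bound of \eqref{seedest} for every $\beta\in I$.

Let $\mu(\beta)=\int\sigma(\tau)$. From \eqref{zeta} and \eqref{lin} we get $t\frac d{dt}\int\sigma\zeta\ge-(n+1)\int\sigma\zeta$, and so
$$\int\sigma(t)\zeta(t)\le(\tau/t)^{n+1}\mu(\beta)\qquad\text{for }t_*\le t\le\tau.$$
At $t=t_*$ this gives $\beta\le C(\tau/t_*)^{n+1}\mu(\beta)$. We now use the local $L^1$--$L^\infty$ estimate for \eqref{lin} on the time interval $[\max(t_*,t/2),t]$, together with this bound on the initial value when $t\le2t_*$. It yields
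$$\sigma\le Ct^{-n/2}(\tau/t)^{n+1}\mu(\beta)\qquad\text{for }|y|\le L.$$
Another use of \eqref{ext} gives
\begin{equation}\label{final}
\sigma(\tau)\le C_1\mu(\beta)\tau^{-n/2}\zeta(\tau)\qquad\text{for all }\beta\in I.
\end{equation}

\medskip
\noindent\emph{Step 3: The choice of $\beta$.} The function $\mu(\beta)$ vanishes at $0$. It is continuous and strictly increasing on the set of all $\beta$ for which the solution exists up to time $\tau$. Suppose that $\mu(\beta)\le\eta\tau^{n/2}A(\tau)$ for all $\beta\in I$. Then $\sigma(\tau)\le C_1\eta A(\tau)$ by \eqref{final}. For small $\eta$, comparison with the ODE gives $\sigma\le A(\tau)$ on $[\tau,2\tau]$. So the solutions with $\beta\in I$ are uniformly bounded on $[t_*,2\tau]$, and $\beta^*\in I$, which is false. Hence every admissible $\mu$ equals $\mu(\beta)$ for a unique $\beta$. This $\beta$ lies in $I$, so \eqref{seedest} holds.

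Finally, fix $t_*$ and $\tau$. The numbers $\beta$ and the functions $F(\sigma)+V\sigma$ are uniformly bounded. So the seeds are equicontinuous, and they decay uniformly at infinity by \eqref{seedest}. This gives the compactness. Continuity follows from compactness and the uniqueness of $\beta$. \qed

\section{Proof of Proposition \ref{amp}.}\label{secamp}

We may assume $b\ne0$. Let $\bar g(s)=\max_{|z|\le s}|F'(z)|$. For $s\ge1$, the quantities $\bar g(s)$, $\bar g(2s)$ and $g(s)$ are comparable. Condition \eqref{S1} is equivalent to $\int_0^1\bar g(t^{-n/2})\,dt=\infty$. We use a parameter $\rho\to0$. Constants $C'$ may depend on $v_0$ and $b$, but not on $\rho$.

\medskip
\noindent\emph{Step 1: One bump.} By \eqref{S1} there is $\tau\in(0,\rho^2)$ such that
$$\int_0^{t_\rho}\bar g(H(t))\,dt=\ln2,\qquad\text{where }t_\rho=\rho^2-\tau,\quad H(t)=\rho^n(t+\tau)^{-n/2}.$$
Note that $H\ge1$ on $[0,t_\rho]$ and $3\rho^nG_{t+\tau}\le\frac67H(t)$. Let $U$ be the solution in $\R^n$ with datum $\rho^nG_\tau$. The function $\rho^nG_{t+\tau}\exp\int_0^t\bar g(H)$ is a supersolution, so
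$$\rho^nG_{t+\tau}\le U(t)\le2\rho^nG_{t+\tau}\qquad\text{on }[0,t_\rho].$$
For $|x|^2\le t+\tau$ it follows that $F(U)\ge cH\bar g(H)$. Integrating the equation, we find
\begin{equation}\label{gain}
\int U(t_\rho)=\vartheta_\rho\,\rho^n,\qquad1+c_0\le\vartheta_\rho\le2,
\end{equation}
where $c_0>0$ depends only on $n,p,\alpha$. We set $\theta=1/(1+c_0)$.

\medskip
\noindent\emph{Step 2: The cloud.} Divide $\R^n$ into cubes $Q$ of side $\sqrt\rho$. In each of them place $\lfloor|\int_Qb|/(\vartheta_\rho\rho^n)\rfloor$ points $x_i$, and give them the sign $\epsilon_i$ of $\int_Qb$. Since $b$ is bounded, we can keep all points at mutual distances at least $\rho/C'$. As $\rho\to0$,
\begin{equation}\label{weak}
\vartheta_\rho\,\rho^n\sum_i\epsilon_i\delta_{x_i}\rightharpoonup b\quad\text{as measures}.
\end{equation}
Fix $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ near the support of $b$. Define
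$$b'=\chi\sum_i\epsilon_i\rho^nG_\tau(\cdot-x_i),\qquad\Gamma(t)=\sum_i\rho^nG_{t+\tau}(\cdot-x_i).$$
Then $\|b'\|_{L^1}\le\|\Gamma(t)\|_{L^1}\le\theta\|b\|_{L^1}$. For $t\le t_\rho$ we have $\rho^nG_{t+\tau}(z)\le C(\rho/|z|)^{n+1}$. Hence, if we remove from $\Gamma(x,t)$ the term of a point $x_i$ nearest to $x$, the remaining sum is at most $C'$.

Let $v$ be the solution with datum $v_0$, which is bounded by $C'$ on $[0,t_\rho]$ for small $\rho$. On $[0,t_\rho]$ we have $|v|+3\Gamma\le R(t):=\max(H(t),C')$ for a larger $C'$, and
\begin{equation}\label{lip}
\int_0^{t_\rho}\bar g(R(t))\,dt\le\ln2+o(1).
\end{equation}
As long as $|u'|\le R$, comparison gives $|u'-v|\le(2+o(1))\Gamma$. So $u'$ exists on $[0,t_\rho]$, and $|u'-v|\le3\Gamma$ there. In particular $|u'(t_\rho)|\le C'$. Since $u(t)-v(t)\to b$ in $L^1$ as $t\to0$, we also get, for small $\rho$,
\begin{equation}\label{early}
\sup_{[0,t_\rho]}\|u'-u\|_{L^1}+\int_0^{t_\rho}\|F(u')-F(u)\|_{L^1}\,dt\le C\|b\|_{L^1}.
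\end{equation}

\medskip
\noindent\emph{Step 3: The bumps do not interact.} Let $U_i=U(\cdot-x_i,t)$ and $\tilde u=v+\chi\sum_i\epsilon_iU_i$. Then $\tilde u(0)=u'(0)$, and
$$\Delta\tilde u+F(\tilde u)-\partial_t\tilde u=\mathcal R+[\Delta,\chi]\sum_i\epsilon_iU_i,\qquad\mathcal R=F(\tilde u)-F(v)-\chi\sum_i\epsilon_iF(U_i).$$
The commutator is exponentially small, by the Gaussian bound on $U$ and interior gradient estimates.

Fix a large number $N$. Given $(x,t)$, let $x_i$ be a point nearest to $x$. If $U_i\ge N$, then $\chi(x)=1$ for small $\rho$, and $|\tilde u-\epsilon_iU_i|\le C'$. Thus
$$|\mathcal R|\le C'\bar g(U_i)\le C'N^{-1}\bar g(H)\Gamma.$$
If $U_i<N$, then $|\mathcal R|\le C_N'\Gamma$. So the norm of $\mathcal R$ in $L^1(\Omega\times(0,t_\rho))$ is at most $C'/N+C'_N\rho^2$. As $N$ is arbitrary, this norm tends to $0$. By \eqref{lip} and Gronwall's lemma, $\|(u'-\tilde u)(t_\rho)\|_{L^1}\to0$. Therefore
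$$z_\rho:=(u'-u)(t_\rho)=\Big[\chi\sum_i\epsilon_iU_i(t_\rho)-b\Big]+o(1)\qquad\text{in }L^1.$$
The bracket is uniformly bounded and supported in a fixed compact set. It tends weakly to $0$ by \eqref{gain} and \eqref{weak}. Since $z_\rho$ is also uniformly bounded, $e^{t\Delta}z_\rho\to0$ in $L^1\cap L^\infty$ for every $t>0$. Here $e^{t\Delta}$ is the heat semigroup of $\Omega$.

\medskip
\noindent\emph{Step 4: Later times.} Let $X$ be $L^1$ or $L^\infty$. By dominated convergence, $\int_0^T\|e^{t\Delta}z_\rho\|_X\,dt\to0$. As long as $|u'|\le\|u\|_{L^\infty}+\|z_\rho\|_{L^\infty}+1$, Duhamel's formula and Gronwall's lemma give
$$\|(u'-u)(t)\|_X\le\|e^{(t-t_\rho)\Delta}z_\rho\|_X+o(1),\qquad\text{uniformly for }t_\rho\le t\le T.$$
The case $X=L^\infty$ shows that the assumed bound persists up to time $T$. It follows that $u'-u\to0$ in $L^1\cap L^\infty$ uniformly on $[\delta,T]$, and that $F(u')-F(u)\to0$ in $L^1(\Omega\times(t_\rho,T))$. Moreover $\|(u'-u)(t)\|_{L^1}\le\|z_\rho\|_{L^1}+o(1)$ on $[t_\rho,T]$. Together with \eqref{early}, this proves the proposition for small $\rho$. \qed

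\section{Proof of Theorem \ref{thno}.}

Let $\varrho=e^{-|y|^2/4}$. We use the energy of Giga and Kohn \cite{GK},
$$\mathcal E[w]=\int\Big(\frac12|\nabla w|^2+\frac{w^2}{2(p-1)}-\frac{|w|^{p+1}}{p+1}\Big)\varrho\,dy.$$
Since $p>p_S$, we have $2(m+1)=m(p+1)<n$. So $\mathcal E[\mu|y|^{-m}]$ is finite, and we fix $\mu$ so large that it is negative. Let $u_0=\mu|x|^{-m}\chi(x)$, where $\chi\in C_c^\infty$ equals $1$ near $0$. Then $u_0\in L^q$.

Suppose that $u$ is a classical $L^q$ solution on $[0,T]$. For $0<t_0<T$ set
$$w(y,s)=(t_0-t)^{m/2}u(y\sqrt{t_0-t},t),\qquad s=-\ln(t_0-t)>s_0=-\ln t_0.$$
The initial value is $w_0=\mu|y|^{-m}\chi(\sqrt{t_0}\,y)$, and we fix $t_0$ so small that $\mathcal E[w_0]<0$. For $s>s_0$,
$$\partial_sw=\varrho^{-1}\nabla\cdot(\varrho\nabla w)-\frac w{p-1}+|w|^{p-1}w,$$
so $\mathcal E[w(s)]$ is nonincreasing. It tends to $0$ as $s\to\infty$, because $u$ and $\nabla u$ are bounded near $t_0$. Hence $\mathcal E[w(s)]\ge0$ for all $s>s_0$.

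On the other hand, $w(s)\to w_0$ in $L^{p+1}_\varrho$ as $s\downarrow s_0$, since $q\ge p+1$. Multiplying the equation by $(w-w_0)\varrho$ therefore gives
$$\frac d{ds}\int(w-w_0)^2\varrho\le\int|\nabla w_0|^2\varrho-\int|\nabla w|^2\varrho+o(1)\qquad\text{as }s\downarrow s_0.$$
Integrating from $s_0$, we see that $\liminf_{s\downarrow s_0}\int|\nabla w|^2\varrho\le\int|\nabla w_0|^2\varrho$. Thus $\liminf_{s\downarrow s_0}\mathcal E[w(s)]\le\mathcal E[w_0]<0$, a contradiction. \qed

\appendix
\section{Some auxiliary lemmas.}

\begin{lemma}[Properties of the amplitude]\label{lemA}
If $K$ is large, the following hold for $0<t\le2T$.
\begin{itemize}
\item[$(i)$] $m/2\le-2tA'/A\le m'$. The function $\Theta(t)=t^{n/2}A(t)^q$ is nondecreasing, and $\Theta(0^+)=0$.
\item[$(ii)$] If $|s|\le RA(t)$, then $t(g(s)+|F'(s)|)\le C_R(|s|/A(t))^\kappa$. If $s\ge A(t)$, then $tg(s)\ge c(s/A(t))^\kappa$.
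\item[$(iii)$] The functions $z\mapsto tF'(A(t)z)$ are equicontinuous on bounded sets.
\end{itemize}
\end{lemma}

\begin{proof}
We have $-2tA'/A=m(1-\alpha/\ln(K/t))$. Condition \eqref{Sq} says that $mq<n$, or that $mq=n$ and $\alpha>0$. This gives $(i)$.

Next, $tg(A(t))$ lies between two positive constants. The numbers $\ln(A^2z^2+2)$ and $\ln(A^2+2)$ are at least $\ln2$, and they differ by at most $2|\ln|z||$. Hence
$$c|z|^{p-1}(1+|\ln|z||)^{-|\alpha|}\le tg(A(t)z)\le C|z|^{p-1}(1+|\ln|z||)^{|\alpha|}.$$
Since $|F'(s)|+|sF''(s)|\le Cg(s)$, this proves $(ii)$. It also bounds the derivative of $z\mapsto tF'(A(t)z)$ by $C_R|z|^{\kappa-1}$ for $0<|z|\le R$, which proves $(iii)$.
\end{proof}

The next lemma is obtained by the method of Pol\'a\v cik, Quittner and Souplet \cite{PQS}. See \cite{So} for estimates of this kind without scale invariance. It is the only place where $p<p_S$ is used.

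\begin{lemma}[A universal bound]\label{univ}
Let $1<p<p_S$. Let $\sigma\ge0$ be a bounded solution of $\partial_t\sigma=\Delta\sigma+F(\sigma)+V\sigma$ in $\{|x-x_0|<\rho,\ |t-t_0|<\rho^2\}$, with $V$ bounded. Then
$$g(\sigma(x_0,t_0))\le C(n,p,\alpha)\big(1+\rho^{-2}+\|V\|_{L^\infty}\big).$$
\end{lemma}

\begin{proof}
Suppose that the bound fails along a sequence $\sigma_k,V_k,\rho_k$, with constants tending to infinity. We apply the doubling lemma \cite[Part I, Lemma 5.1]{PQS} to $g(\sigma_k)^{1/2}$, with the parabolic distance. After passing to a subsequence, it gives points $(x_k,t_k)$ at which the values $s_k=\sigma_k(x_k,t_k)$ and $\lambda_k=g(s_k)^{-1/2}$ have two properties. First, $\lambda_k^2(1+\|V_k\|_{L^\infty})\to0$. Second, $\sigma_k$ is defined and satisfies $g(\sigma_k)\le4g(s_k)$ within parabolic distance $k\lambda_k$ of $(x_k,t_k)$.

In particular $s_k\to\infty$, so $g(s_kz)/g(s_k)\to z^{p-1}$ locally uniformly in $z\ge0$. The functions
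$$v_k(y,s)=s_k^{-1}\sigma_k(x_k+\lambda_ky,t_k+\lambda_k^2s)$$
are uniformly bounded on sets that exhaust $\R^n\times\R$. A subsequence converges to a solution $v\ge0$ of $\partial_sv=\Delta v+v^p$ with $v(0,0)=1$. By the strong maximum principle and forward uniqueness, $v>0$. But Quittner \cite{Q} proved that for $1<p<p_S$ this equation has no positive classical solution on $\R^n\times\R$.
\end{proof}

The last bound is implicit in \cite{DNZ}. We include a short proof.

\begin{lemma}\label{lemdom}
Let $u\ge0$ be a solution satisfying \eqref{dnz1} and \eqref{dnz2}. Then $\sup_{t<T}u(x,t)$ is at most $Cu^*(x)$ for small $x\ne0$, and it is bounded outside every neighborhood of the origin.
\end{lemma}

\begin{proof}
By \cite[Lemma A.1]{DNZ}, $\psi(t)\sim c\,((T-t)|\ln(T-t)|^\alpha)^{-1/(p-1)}$. Hence $|F'(\psi(t))|\le C/(T-t)$. Fix $\gamma>0$ with $F(2\gamma s)\le\gamma F(s)$ for large $s$. By \eqref{dnz1} there are $N\ge1$ and $t_1$ close to $T$ such that
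$$u\le\gamma\psi(t)\qquad\text{for }t\ge t_1,\quad|x|\ge R(t):=N\sqrt{(T-t)|\ln(T-t)|}.$$
Given $x_0\ne0$, let $t_0\ge t_1$ be the first time with $2R(t_0)\le|x_0|$. Put $\rho^2=T-t_0$ and $\phi=\rho^{-2}(\rho^2-|x-x_0|^2)^2$. In the ball $B(x_0,\rho)$ we have $|\Delta\phi|\le C$ and $|\nabla\phi|^2\le16\phi$. So for a small constant $c$, the function $W=2\gamma\psi(t-c\phi)$ satisfies
$$\partial_tW-\Delta W=2\gamma F(\psi)\big(1+c\Delta\phi-c^2F'(\psi)|\nabla\phi|^2\big)\ge\gamma F(\psi)\ge F(W),$$
and $W\ge u$ on the parabolic boundary of $B(x_0,\rho)\times[t_0,T)$. Hence $u(x_0,t)\le2\gamma\psi(T-c\rho^2)\le C\psi(t_0)$ for $t\ge t_0$. For $t\le t_0$ the same bound follows from \eqref{dnz1}. Finally, $\psi(t_0)$ is bounded when $x_0$ stays away from $0$, and it is comparable to $u^*(x_0)$ for small $x_0$ by \eqref{dnz2}.
\end{proof}

\end{document}
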